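\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}

\def\F{{\mathbb{F}}}
\def\P{{\mathbb{P}}}
\def\bF{{\overline{\mathbb{F}}}}
\def\V{{\mathbf{V}}}
\def\m{{\mathfrak{m}}}
\DeclareMathOperator{\Ch}{Ch}

\begin{document}

\title{Variety Evasion and the Griffiths--Harris Conjecture\\ over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that almost every hypersurface $X$ of large degree $d$ over a fixed finite field satisfies the degree conjecture of Griffiths and Harris up to degree $d^2/\log^4 d$. Every curve in this range, defined over any extension field, is the intersection of $X$ with a surface and has degree divisible by $d$. Some bound on the degree is necessary if the Tate conjecture holds. The result extends to complete intersections whose degrees are separated by polylogarithmic factors. This gives projective varieties, over every finite field, that evade all varieties up to the optimal degree threshold. Dvir, Koll\'ar and Lovett had derived this threshold from the conjecture, for very general complete intersections.
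\end{abstract}

\section{Introduction}\label{sec-intro}

This paper is about varieties over a finite field $\F$ that contain no unexpected subvarieties of low degree. If such a variety has codimension $k$, then it meets every $k$-dimensional variety of small degree in finitely many points, and its $\F$-points form a {\em variety evasive set}. Dvir, Koll\'ar and Lovett \cite{DKL}, extending \cite{DL}, gave explicit affine examples. Lim, Nie and Zeng \cite{LNZ} found projective examples of smaller degree over sufficiently large fields, and Brakensiek et al.\ \cite{BCC} obtained nearly optimal explicit sets that evade subspaces of constant dimension.

The last section of \cite{DKL} describes what the ideal projective statement should be. Griffiths and Harris \cite{GH} conjectured that on a very general hypersurface of large degree $d$, every curve has degree divisible by $d$. It is shown in \cite{DKL} that, under this conjecture, a very general complete intersection of large coprime degrees $d_1,\ldots,d_k$ has finite intersection with every $k$-dimensional variety of degree less than $\min_i d_i$, and that this threshold cannot be raised. As the authors point out, `very general' excludes countably many subvarieties of the parameter space, so even a proof of the conjecture need not give a single example over a countable field. Over finite fields the conjecture is in fact expected to fail (see Section~\ref{sec-compare}).

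We prove that it holds over every finite field, including $\F_2$, for subvarieties of degree up to nearly $d^2$, and for almost all hypersurfaces. The version for complete intersections gives the optimal threshold above. It needs no conjecture and no coprimality, but it requires consecutive degrees to be separated by a polylogarithmic factor. Our varieties are random, and we do not know how to make them explicit.

The closest earlier results over finite fields are the Bertini theorems of Poonen \cite{Poonen} and of Charles and Poonen \cite{CharlesPoonen}. The latter says that a random hypersurface of large degree has irreducible intersection with one fixed geometrically irreducible variety of dimension at least two. We need this for all varieties at once, defined over arbitrary extensions of $\F$ by equations of degree almost $d$. There are infinitely many of these, so a union bound is not available. Dimension counting does not suffice either, since a subvariety of the parameter space can have large codimension and still contain all of its $\F$-points. Our main tool (Lemma~\ref{lem-sieve}) deals with this when the unwanted conditions are {\em linear} in the random coefficients. Most of the proof consists of expressing containment, tangency and reducibility by many linear conditions. For tangency we use Poonen's device of adding $p$-th powers \cite{Poonen}. For reducibility we use the trace test from polynomial factorization and numerical algebraic geometry (see, for example, \cite{SVW}).

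\paragraph{Organization:} Section~\ref{sec-results} states the two main theorems. Section~\ref{sec-lemmas} collects the lemmas, and the theorems are proved in Sections~\ref{sec-proofbertini} and~\ref{sec-proofmain}. Section~\ref{sec-evasive} returns to variety evasion. Section~\ref{sec-compare} compares our results with those on very general varieties and discusses their limits.

\section{Subvarieties of Random Complete Intersections}\label{sec-results}

Fix $n\geq 3$ and a prime $p$. Let $\F=\F_q$ be a finite field of characteristic $p$ and let $\bF$ be its algebraic closure. All varieties are taken over $\bF$, and the degree of a variety is the sum of the degrees of its components. We write $\V(f_1,\ldots,f_k)$ for the common zero set of the $f_i$. A {\em random} form or polynomial has independent uniform coefficients in $\F$. All constants, including those in $O(\cdot)$, depend only on $n$ and $p$.

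A variety in $\P^n$ is {\em cut out in degree $\delta$} if it is the common zero set of some forms of degree at most $\delta$. An irreducible variety has {\em level $\delta$} if it is a component of a variety cut out in degree $\delta$. Every variety $Y$ is cut out in degree $\deg Y$ \cite{Heintz}.

Our first theorem says that a random hypersurface is in general position with respect to all varieties whose equations have slightly lower degree.

\begin{thm}\label{thm-bertini}
There is a constant $c>0$ with the following property. Let $f$ be a random form of degree $d\geq 3$ and let $X=\V(f)\subset\P^n$. With probability $1-O(2^{-d/4})$:
\begin{enumerate}
\item $X$ contains no positive-dimensional variety of level $cd/\log d$.
\item For every irreducible $Y\subset \P^n$ of dimension at least two that is cut out in degree $d/\log^2 d$, the variety $Y\cap X$ is irreducible, of dimension $\dim Y-1$ and degree $d\cdot\deg Y$.
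\end{enumerate}
\end{thm}

Both bounds are optimal up to the logarithms, as $X$ itself is cut out in degree $d$. From Theorem~\ref{thm-bertini} we deduce our main result.

\begin{thm}\label{thm-main}
Let $1\leq k<n$ and let $3\leq d_1<\cdots<d_k$ satisfy $d_i\leq d_{i+1}/\log^2 d_{i+1}$ for all $i<k$. Let $X=\V(f_1,\ldots,f_k)\subset\P^n$, where the $f_i$ are independent random forms of degrees $d_i$. With probability $1-O(2^{-d_1/4})$, every irreducible $Z\subset X$ of positive dimension with
$$
\deg Z\leq d_1\cdots d_k\cdot \frac{d_1}{(\log d_k)^{2k+2}}
$$
is of the form $Z=Y\cap X$, where $Y\subset\P^n$ is irreducible of dimension $\dim Z+k$, and
$$
\deg Z=d_1\cdots d_k\cdot\deg Y.
$$
\end{thm}

For $k=1$ the range is $\deg Z\leq d^2/\log^4 d$. We stress that $Z$ is not assumed to be defined over $\F$, or over an extension of bounded degree.

\section{Four Lemmas}\label{sec-lemmas}

\subsection{Two lemmas on random linear conditions}

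A system of linear equations of rank $R$ holds for a random vector with probability at most $2^{-R}$. The next lemma gives a similar bound for an entire algebraic family of systems.

\begin{lem}\label{lem-sieve}
Let $A$ be a matrix and let $v_0,\ldots,v_N$ be column vectors, all with the same number of rows, which is at most $D$. Suppose their entries are polynomials of degree at most $D$ in $\bF[a_1,\ldots,a_m]$. Let $\xi\in\F^N$ be uniform. Then, except with probability $2(4D^2)^m(5/8)^R$, there is no $a\in\bF^m$ for which
\begin{enumerate}
\item $v_1(a),\ldots,v_N(a)$ have rank at least $R$ modulo the column space of $A(a)$, and
\item $v_0(a)+\sum_i\xi_iv_i(a)$ lies in that column space.
\end{enumerate}
\end{lem}

\begin{proof}
Give an irreducible $W\subset\bF^m$ the weight $\omega(W)=\deg W\cdot(4D^2)^{\dim W}$. If $P$ has degree at most $D^2$ and does not vanish on $W$, then B\'ezout's inequality shows that the components of $W\cap\V(P)$ have total weight at most $\omega(W)/4$.

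Given $W$, work over its function field and choose a maximal independent set of columns of $A$. Extend it, by vectors $v_i$ with $i\in I_W$, to a basis for the span of the columns of $A$ and $v_1,\ldots,v_N$. Let $M_W$ be a maximal minor of the chosen columns that does not vanish on $W$, and put $W^\circ=W\setminus\V(M_W)$. Ranks cannot increase under specialization, so at every point of $W^\circ$ the chosen columns are still bases of the two spans. Start with $W=\bF^m$ and repeat the construction on the components of $W\cap\V(M_W)$. This covers $\bF^m$ by sets $W^\circ$, independent of $\xi$, with $\sum\omega(W)\leq 2(4D^2)^m$. It is therefore enough to bound by $\omega(W)(5/8)^R$ the probability that a given $W^\circ$ contains a point satisfying (1) and (2).

By (1) we may assume $|I_W|\geq R$. Fix all $\xi_i$ with $i\notin I_W$. By Cramer's rule, a point of $W^\circ$ that satisfies (2) also satisfies
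$$
\xi_i\, M_W(a)-P_i(a)=0\qquad (i\in I_W),
$$
where the $P_i$ are now fixed polynomials of degree at most $D^2$.

Reveal the remaining $\xi_i$ one at a time, and keep a list of irreducible varieties, initially just $W$. At step $i$, discard the members on which $M_W$ vanishes, and replace every other member $W'$ by the components of $W'\cap\V(\xi_iM_W-P_i)$. At most one value of $\xi_i$ makes this polynomial vanish on $W'$. Hence each step multiplies the expected total weight by at most $\frac12+\frac12\cdot\frac14=\frac58$. If a solution exists in $W^\circ$, then the final list is nonempty and has weight at least one. Markov's inequality finishes the proof.
\end{proof}

\begin{remark}
The logarithm of $D$ multiplies only the number $m$ of parameters. Each linear condition gains a constant factor, even when $D$ is much larger than $q$.
\end{remark}

The second lemma applies this to vanishing on a component of a system of equations. The component may be non-reduced. We get around this by raising to a power of $p$, which keeps the condition linear.

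\begin{lem}\label{lem-component}
Let $s\leq n$ and $D\geq2$, and let $g_1,\ldots,g_s,F_0,\ldots,F_N\in\bF[a_1,\ldots,a_m,x_1,\ldots,x_n]$ have degree at most $D$. Let $\xi\in\F^N$ be uniform. Then, except with probability $D^{O(m+1)}(5/8)^R$, there are no $a\in\bF^m$ and component $Z$ of $\V(g_1(a,\cdot),\ldots,g_s(a,\cdot))\subset\bF^n$ for which
\begin{enumerate}
\item $F_1(a,\cdot),\ldots,F_N(a,\cdot)$ span a space of functions on $Z$ of dimension at least $R$, and
\item $F_0(a,\cdot)+\sum_i\xi_iF_i(a,\cdot)$ vanishes on $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Q$ be a power of $p$ with $D^n\leq Q\leq pD^n$, and put $M=QD^{n+1}+1$. Suppose that $a$ and $Z$ exist, and let $(g)\subset\bF[x]$ be the ideal of the specialized equations. By B\'ezout's inequality, both $\deg Z$ and the length of $\bF[x]/(g)$ at the generic point of $Z$ are at most $D^n$. So if $F$ vanishes on $Z$, then $F^Q\in(g)$ locally at a general point $y\in Z$. In particular,
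\begin{equation}\label{eq-power}
F^Q\in(g)+\m_y^M,
\end{equation}
where $\m_y$ is the maximal ideal of $y$. Conversely, suppose $\deg F\leq D$ and \eqref{eq-power} holds at a smooth point $y$ of $Z$. Then $F|_Z$ vanishes at $y$ to order greater than $D\cdot\deg Z$, and so $F|_Z=0$.

Apply Lemma~\ref{lem-sieve} with parameters $(a,y)$ in the space $\bF[x]/\m_y^M$, using the basis $(x-y)^\alpha$. The columns of $A$ are the elements $(x-y)^\alpha g_j$, and $v_i=F_i^Q$. The random coefficients are the $\xi_i^Q$, which are again independent and uniform. The number of rows and the degrees are $D^{O(1)}$. Condition (2) of that lemma follows from \eqref{eq-power}. Condition (1) follows from the converse, because $\sum\lambda_iF_i^Q=(\sum\lambda_i^{1/Q}F_i)^Q$.
\end{proof}

\subsection{Two lemmas on equations of varieties}

Let $Y$ be irreducible of dimension $w$, and view it in an affine chart that it meets. Its Hilbert function $H_Y(\nu)$ is the dimension of the space of functions on $Y$ given by polynomials of degree at most $\nu$. We use Chardin's upper bound \cite{Chardin},
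\begin{equation}\label{eq-upper}
H_Y(\nu)\leq\deg Y\cdot\binom{\nu+w}{w}.
\end{equation}
The first part of the next lemma is a form of a theorem of Chardin and Philippon \cite{ChardinPhilippon}. We include a short proof that works in every characteristic.

\begin{lem}\label{lem-hilbert}
Let $Y$ be irreducible of dimension $w$, degree $b$ and level $\delta$, where $\delta\geq1$ is an integer.
\begin{enumerate}
\item For $\nu\geq n\delta$ we have $H_Y(\nu)\geq b\binom{\nu-n\delta+w}{w}$.
\item If $w=2$, the gradients of the polynomials of degree at most $12n\delta$ that vanish on $Y$ have rank $n-2$ at a general point of $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $r=n-w$ and $\mu=n\delta$. Choose linear coordinates $t_1,\ldots,t_w,y_1,\ldots,y_r$ so that the function field $L$ of $Y$ is separable of degree $b$ over $K=\bF(t)$. By taking general linear combinations, choose $g_1,\ldots,g_r$ of degree at most $\delta$ such that $Y$ is a component of $\V(g)$. Over $\overline K$, the variety $Y$ gives $b$ distinct isolated zeros of $g$.

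Write $g_i(y)-g_i(z)=\sum_jg_{ij}(y,z)(y_j-z_j)$ with $\deg g_{ij}<\delta$, and let $\Delta(y,z)=\det(g_{ij})$. Let $z$ be one of the $b$ zeros and let $\mathcal O$ be the local ring of $\overline K[y]/(g)$ at $z$. Then $\Delta(\cdot,z)$ is nonzero in $\mathcal O$, since it generates the socle of this complete intersection \cite{Wiebe}. For any other zero $z'$, Cramer's rule gives $(y_j-z'_j)\Delta(y,z')\in(g)$ for all $j$, so $\Delta(\cdot,z')=0$ in $\mathcal O$. Applying a suitable linear functional on $\mathcal O$ to $\Delta(\cdot,z')$, we get a polynomial in $z'$ of degree at most $\mu$ that is nonzero at $z$ and vanishes at the other zeros. It follows that some $b$ monomials in $y$ of degree at most $\mu$ form a $K$-basis of $L$. Multiplying them by monomials in $t$ proves (1).

If (2) fails, there is a nonzero $u\in L^r$ such that $\partial_uP=\sum_ju_j\,\partial P/\partial y_j$ is zero in $L$ for every $P\in\bF[t,y]$ of degree at most $12\mu$ that vanishes on $Y$. Consider the $K$-linear map
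$$
\Psi:K[y]\to L\oplus L,\qquad \Psi(P)=(P,\partial_uP).
$$
Since the polynomials of degree at most $\mu$ span $L$, the kernel of $K[y]\to L$ is generated in degree at most $\mu+1$. By separability, one such generator $G$ has $\partial_uG\neq0$. Using the multiples of $G$, we see that $\Psi$ is already onto in $y$-degree at most $2\mu+1$. So $2b$ monomials in $y$ of degree at most $2\mu+1$ have $K$-independent images. Multiplying by monomials in $t$ shows that the elements of $\bF[t,y]$ of degree at most $12\mu$ have an image of $\bF$-dimension at least $2b\binom{10\mu+1}{2}$. By the choice of $u$, this dimension equals $H_Y(12\mu)$, which is at most $b\binom{12\mu+2}{2}$. This is a contradiction.
\end{proof}

The last lemma lets us describe equations for $Y$ with about $H_Y(\delta)$ parameters, which can be far fewer than the number of their coefficients.

\begin{lem}\label{lem-template}
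Let $d\geq2$, $\delta\leq d$ and $H\geq1$. There is a list of $d^{O(H)}$ polynomials $G(a,x)$, called {\em templates}, each with at most $H+1$ parameters $a$ and of total degree $d^{O(1)}$, with the following property. Let $I$ be a subspace of codimension at most $H$ in the polynomials of degree at most $\delta$. Then for some template $G$, the polynomials $G(a,\cdot)$ that lie in $I$ are not covered by finitely many proper subspaces of $I$.
\end{lem}

\begin{proof}
List the monomials of degree at most $\delta$ as $M_1,M_2,\ldots$. For every set $B$ of at most $H$ indices take the template
$$
\sum_{i\in B}a_iM_i+\sum_{i\notin B}a_0^{\,i}M_i.
$$
Given $I$, let $B$ index a basis of the quotient by $I$. The coefficients of the $M_i$ with $i\notin B$ are then coordinates on $I$. So the specializations lying in $I$ form the curve $(a_0^i)_{i\notin B}$, which meets each proper subspace in finitely many points.
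\end{proof}

\section{Proof of Theorem~\ref{thm-bertini}}\label{sec-proofbertini}

We may assume that $d$ is large. Put
$$
\delta_1=\lfloor cd/\log d\rfloor,\qquad \delta=\lfloor d/\log^2d\rfloor,
$$
where $c$ is a small constant chosen below. Every irreducible variety meets one of the $n+1$ standard charts. At the cost of a factor $n+1$ in the probabilities, we consider only those that meet the chart $x_0=1$. There $f$ is a random polynomial of degree at most $d$.

\subsection{Containment}

Suppose $X$ contains a positive-dimensional variety of level $\delta_1$. Cutting with general hyperplanes gives an irreducible curve $C\subset X$ of level $\delta_1$. Let $e=\deg C$, and let $I$ be the space of polynomials of degree at most $\delta_1$ that vanish on $C$. By \eqref{eq-upper}, $I$ has codimension at most $2e\delta_1$. Using the template from Lemma~\ref{lem-template}, choose $g_1,\ldots,g_{n-1}\in I$ in turn, so that $g_i$ vanishes on no component of $\V(g_1,\ldots,g_{i-1})$ that properly contains $C$. This is possible because $C$ is a component of $\V(I)$. Then $C$ is a component of $\V(g_1,\ldots,g_{n-1})$.

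For a given $e$, this system belongs to one of $d^{O(e\delta_1)}$ families, each with $O(e\delta_1)$ parameters. Lemma~\ref{lem-hilbert} gives $H_C(d)\geq ed/2$. Apply Lemma~\ref{lem-component} with $F_0=0$ and with the monomials of degree at most $d$ as the other $F_i$. The probability that some $C$ exists is at most
$$
\sum_{e\geq1}d^{O(e\delta_1)}(5/8)^{ed/2}.
$$
This is $O(2^{-d/4})$ if $c$ is small enough, which proves part (1). We fix such a $c$. Note that $\delta=o(\delta_1)$ and $\delta^2\log d=o(\delta_1^2)$.

It remains to bound the probability that (1) holds and (2) fails. By the classical Bertini theorem we may cut $Y$ with a general linear space over $\bF$, so it is enough to treat irreducible surfaces $S$ cut out in degree $\delta$. Let $b=\deg S\leq d^n$. By (1), $S\not\subset X$, and every form of degree at most $\delta_1$ that vanishes on a component $C$ of $S\cap X$ vanishes on $S$. Indeed, otherwise $C$ would have level $\delta_1$. In particular $C$ meets our chart, and Lemma~\ref{lem-hilbert} and \eqref{eq-upper} give
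\begin{equation}\label{eq-large}
H_C(\delta_1)=H_S(\delta_1)\geq b\delta_1^2/4,\qquad \deg C\geq b\delta_1/8.
\end{equation}

By \eqref{eq-upper} and Lemmas~\ref{lem-hilbert} and~\ref{lem-template}, there are polynomials $g=(g_1,\ldots,g_{n-2})$ of degree at most $12n\delta$ that vanish on $S$ and have independent gradients at its general point. For a given $b$, the tuple $g$ can be taken from one of $d^{O(b\delta^2)}$ families, each with $O(b\delta^2)$ parameters. Let $M$ be a maximal minor of the Jacobian of $g$ that does not vanish on $S$. Its degree is less than $\delta_1$, so it vanishes on no component $C$ of $S\cap X$. Hence $\V(g)$ is smooth and coincides with $S$ near a general point of each $C$.

In each of the next two subsections we find $\Omega(b\delta_1^2)$ linear conditions in $O(b\delta^2)$ parameters. The resulting failure probability is
\begin{equation}\label{eq-sum}
\sum_{b\geq1}d^{O(b\delta^2)}\,(5/8)^{\Omega(b\delta_1^2)}=2^{-\Omega(d^2/\log^2d)}.
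\end{equation}

\subsection{Tangency}

Let $x_i,x_j$ be the two variables whose columns are left out of $M$. Define a derivation $\theta$ by letting $\theta P$ be the Jacobian determinant of $(g,x_i,P)$. Thus $\theta x_j=\pm M$. We show that, except with probability \eqref{eq-sum}, $\theta f$ vanishes on no component $C$ of $S\cap X$.

For each of the $O(1)$ choices of $i,j$, generate $f$ as
$$
f=f_0+x_j\phi^p+\psi^p,
$$
where $f_0,\phi,\psi$ are independent random polynomials of degrees at most $d,\delta_1,\delta_1$. Since $p\delta_1<d$, this gives the correct distribution. Both $\phi^p$ and $\psi^p$ are uniform $\F$-linear combinations of the monomials $x^{p\alpha}$ with $|\alpha|\leq\delta_1$. By \eqref{eq-large}, these monomials span a space of dimension at least $b\delta_1^2/4$ on $S$ and on $C$. Also,
$$
\theta f=\theta f_0\pm M\phi^p
$$
does not depend on $\psi$.

Suppose $\theta f$ vanishes on $C$. If it vanishes on all of $S$, fix $f_0$ and apply Lemma~\ref{lem-component} to the component $S$ of $\V(g)$, with $F_0=\theta f_0$ and the polynomials $\pm Mx^{p\alpha}$. Otherwise $C$ is a component of $\V(g,\theta f)$ on which $f$ vanishes. In this case fix $f_0,\phi$ and apply the lemma to that system, with $F_0=f_0+x_j\phi^p$ and the polynomials $x^{p\alpha}$. Summing over the families and over $b$ gives \eqref{eq-sum}.

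We may now assume that $S$ and $X$ meet transversally at the general point of every component. The degrees of the components therefore add up to $bd$.

\subsection{Reducibility}

Suppose $S\cap X$ is reducible, and let $C$ be a component of smallest degree $e$. Then
\begin{equation}\label{eq-e}
b\delta_1/8\leq e\leq bd/2.
\end{equation}
We will expand $C$ in power series along a hyperplane. As $\F$ may be too small to supply a good hyperplane, we use a small extension. Let $\kappa$ be a large integer constant and let $r$ be the least positive integer with $q^r\geq d^\kappa$, so that $r=O(\log d)$. If $r=1$, let $T$ be a fixed subset of $\F$ of size $d^\kappa$. Otherwise let $T=\F_{q^r}$. In both cases $d^\kappa\leq|T|\leq d^{2\kappa}$. For $u\in T^{n+1}$ put $\ell=u_0+\sum_{i\geq1}u_ix_i$, and let $\ell^{(j)}$ be obtained from $\ell$ by raising its coefficients to the power $q^j$.

\begin{claim}\label{claim-hyperplane}
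There is $u\in T^{n+1}$ whose projective hyperplane $\Pi$ has the following properties.
\begin{enumerate}
\item $B=S\cap\Pi$ is an irreducible curve of degree $b$.
\item $C\cap\Pi$ consists of $e$ distinct affine points $y_1,\ldots,y_e$, and the Jacobian of $(g,f,\ell)$ is invertible at each of them.
\item $\ell^{(j)}(y_i)\neq0$ for all $i$ and all $0<j<r$.
\end{enumerate}
\end{claim}

\begin{proof}
Choose $u$ uniformly. Let $\Ch_S(u,v,v')$ and $\Ch_C(u,v)$ be the Chow forms of $S$ and $C$. They have degree $b$ and $e$, respectively, in each group of variables.

Property (1) holds if $\Ch_S(u,\cdot,\cdot)$ is irreducible, which is the case for general $u$ by Bertini's theorem. Kaltofen \cite{Kaltofen} showed that, in any characteristic, the polynomials of degree at most $D$ that are reducible or have degree less than $D$ form the zero set of forms of degree at most $12D^6$ in their coefficients. So (1) holds outside a hypersurface of degree $d^{O(1)}$.

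The form $\Ch_C(u,\cdot)$ is a product of $e$ linear forms, which are pairwise non-proportional for general $u$. The discriminant of its restriction to a general line is then a nonzero polynomial in $u$ of degree at most $2e^2$. Where it is nonzero, $\Pi$ meets $C$ transversally in $e$ points. To get (2), we also require $\Pi$ to miss the $d^{O(1)}$ points of $C$ that lie at infinity or on $\V(\theta f)$. By the Schwartz--Zippel lemma, (1) or (2) fails with probability at most $d^{O(1)}/|T|$, where the exponent does not depend on $\kappa$.

For (3) we may assume $r>1$, and we need $\Ch_C(u,u^{q^j})\neq0$. This is a nonzero polynomial in $u$. Indeed, for $y\in C$ the equations $u\cdot y=u^{q^j}\cdot y=0$ define a subspace of codimension two, unless $y$ is one of the finitely many points of $\P^n(\F_{q^j})$. If $j\leq r/2$, the polynomial has degree at most $2e|T|^{1/2}$. If $j>r/2$, the same holds after the bijective substitution $u=v^{q^{r-j}}$ on $T^{n+1}$, under which $u^{q^j}=v$. So (3) fails with probability at most $2er|T|^{-1/2}$. The claim follows if $\kappa$ is large enough.
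\end{proof}

There are only $d^{O(1)}$ choices of $\ell$ and $e$, so we treat each choice separately. Put $h=\prod_{0<j<r}\ell^{(j)}$. The polynomial $\ell h$ has coefficients in $\F$ and degree at most $r$. Choose an integer $J=\Theta(\delta_1)$ with $J\leq\delta_1/10$ and $(r+1)J\leq d/4$. This time we generate $f$ as
$$
f=f_0+(\ell h)^J\phi,
$$
where $f_0$ and $\phi$ are independent random polynomials of degrees at most $d$ and $d-rJ$. We fix $f_0$ and look for linear conditions on $\phi$.

\paragraph{The conditions.} Let $z_i(t)\in\bF[[t]]^n$ be the branch of $C$ through $y_i$, parametrized by $\ell=t$. For a polynomial $P$, the sum $\sum_iP(z_i(t))$ is the trace of $P$ from the function field of $C$ to $\bF(t)$. Since $\Pi$ does not meet $C$ at infinity, each coordinate $x_j$ is integral over $\bF[t]$, and $x_j/t$ is regular above $t=\infty$. Hence the trace is a polynomial in $t$ of degree at most $\deg P$.

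The polynomials $f$ and $f_0$ agree to first order at $y_i$. So there is a unique power series $y_i(t,s)$ with constant term $y_i$ that solves
$$
g=0,\qquad f_0=s,\qquad \ell=t.
$$
We have $z_i(t)=y_i(t,s_i(t))$, where $s_i(t)=-t^J(h^J\phi)(z_i(t))$. Therefore $z_i(t)\equiv y_i(t,0)$ modulo $t^J$. Modulo $t^{2J}$, the trace of $P$ is then equal to
\begin{equation}\label{eq-trace}
\sum_{i=1}^eP(y_i(t,0))\;-\;t^J\sum_{i=1}^e(h^J\phi)(y_i(t,0))\cdot\frac{\partial}{\partial s}P(y_i(t,s))\Big|_{s=0}.
\end{equation}
For every monomial $P$ of degree less than $J$, the coefficients of $t^J,\ldots,t^{2J-1}$ in \eqref{eq-trace} must vanish. These are $d^{O(1)}$ inhomogeneous linear equations in the coefficients of $\phi$.

\paragraph{The parameters.} As parameters we take those of $g$, the points $y_i$, and the inverses $N_i$ of the Jacobians of $(g,f_0,\ell)$ at $y_i$. Their number is $O(b\delta^2+e)=O(b\delta^2)$. The series $\zeta=y_i(t,s)-y_i$ solves $\zeta=\Phi(t,s,\zeta)$, where
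$$
\Phi(t,s,\zeta)=\zeta-N_i\cdot(g,\;f_0-s,\;\ell-t)(y_i+\zeta).
$$
The constant term of $\Phi$ and its terms linear in $\zeta$ vanish at the true values of the parameters, so we delete them. The remaining coefficients are polynomials of degree $d^{O(1)}$ in the parameters. By induction on $j$, the terms of $\zeta$ of order $j$ in $(t,s)$ are polynomials of degree at most $2j-1$ in these coefficients. So the entries of our linear system are polynomials of degree $d^{O(1)}$ in the parameters.

\begin{claim}\label{claim-rank}
At the true values of the parameters, the linear system has rank at least $bJ^2/4$.
\end{claim}

\begin{proof}
The rank is computed over $\bF$, so we may substitute $\phi=\ell^j\psi$ with $0\leq j<J$ and $\deg\psi\leq\nu=\lceil d/2\rceil$. The second term of \eqref{eq-trace} is then divisible by $t^{J+j}$. Up to sign, its coefficient of $t^{J+j}$ is
$$
\beta(\psi,P)=\sum_{i=1}^eh(y_i)^J\,\psi(y_i)\,dP(w_i),
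$$
where $w_i=\frac{\partial y_i}{\partial s}(0,0)$ is a nonzero tangent vector to $B$ at its smooth point $y_i$. The system is thus block triangular in $j$, and it suffices to show that the bilinear form $\beta$ has rank at least $bJ/4$.

Let $U_1,U_2\subset\bF^e$ be the spaces of vectors $(\psi(y_i))_i$ and $(dP(w_i))_i$, respectively. All $h(y_i)$ are nonzero by Claim~\ref{claim-hyperplane}, so
\begin{equation}\label{eq-rank}
\operatorname{rank}\beta\geq\dim U_1+\dim U_2-e.
\end{equation}
The curve $B$ has level $\delta$, so $H_B(\mu)\geq b(\mu-n\delta+1)$ for all $\mu\geq n\delta$. Comparing this with the Riemann--Roch formula for large $\mu$ shows that the normalization $\widetilde B$ has genus at most $bn\delta$.

The functions $\psi|_B$ that vanish at all $y_i$ are sections of a line bundle of degree $b\nu-e$ on $\widetilde B$. This degree is nonnegative by \eqref{eq-e}. (This is where we use that $C$ is at most half of $S\cap X$.) So these functions form a space of dimension at most $b\nu-e+1$, and
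$$
\dim U_1\geq b(\nu-n\delta+1)-(b\nu-e+1)\geq e-bn\delta.
$$

Now suppose that $\deg P<J$ and $dP(w_i)=0$ for all $i$. The differential $dP$ on $\widetilde B$ has at least $e$ zeros and at most $bJ$ poles, counted with multiplicity. By \eqref{eq-e} we have $e>bJ+2bn\delta$, so $dP=0$. Thus $P|_B$ is the $p$-th power of a section of a fixed line bundle of degree between $0$ and $bJ/p$. Such functions form a space of dimension at most $bJ/2+1$. Hence
$$
\dim U_2\geq b(J-n\delta)-bJ/2-1.
$$
By \eqref{eq-rank}, the rank of $\beta$ is at least $bJ/2-2bn\delta-1\geq bJ/4$.
\end{proof}

Apply Lemma~\ref{lem-sieve} with $A=0$, and sum over $b$, $e$, $\ell$ and the families for $g$. We get the bound \eqref{eq-sum} once more. Outside these events, $S\cap X$ is irreducible of degree $bd$. This proves Theorem~\ref{thm-bertini}.

\section{Proof of Theorem~\ref{thm-main}}\label{sec-proofmain}

We may assume that $d_1$ is large and that each $f_j$ satisfies both conclusions of Theorem~\ref{thm-bertini}. The rest of the argument is deterministic. Put $\lambda=\log d_k$ and
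$$
X_j=\V(f_1,\ldots,f_j),\qquad D_j=d_1\cdots d_j,\qquad\sigma_j=d_1/\lambda^{2j+2},
$$
with $X_0=\P^n$ and $D_0=1$. We prove the following by induction on $j$: every irreducible $Z\subset X_j$ of positive dimension and of degree at most $D_j\sigma_j$ equals $Y\cap X_j$, for an irreducible $Y$ of dimension $\dim Z+j$ with $\deg Z=D_j\deg Y$. For $j=0$ take $Y=Z$.

Let $Z\subset X_{j+1}$ be irreducible of dimension $m\geq1$ and degree $e\leq D_{j+1}\sigma_{j+1}$, and write $d=d_{j+1}$. We first find a variety of small degree in $X_j$ that properly contains $Z$. For $0\leq i\leq n$ put
$$
\gamma_i=(2n)^i\left\lfloor\frac{cd}{(2n)^n\log d}\right\rfloor,
$$
and let $V_i$ be the zero set of all forms of degree at most $\gamma_i$ that vanish on $Z$. The separation of the degrees implies that $f_1,\ldots,f_j$ have degree at most $\gamma_0$. So $X_j\supset V_0\supset\cdots\supset V_n\supset Z$. Choose components $W_i$ of $V_i$ with $W_0\supset\cdots\supset W_n\supset Z$. By part (1) of Theorem~\ref{thm-bertini}, applied to $f_{j+1}$, we have $W_n\neq Z$. All $n+1$ dimensions lie between $m+1$ and $n$, so $W_i=W_{i+1}$ for some $i$. Call this variety $W$, and put $w=\dim W$ and $\gamma=\gamma_{i+1}$.

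The variety $W$ has level $\gamma/(2n)$, and the same forms of degree $\gamma$ vanish on $W$ and on $Z$. By Lemma~\ref{lem-hilbert} and \eqref{eq-upper},
$$
\deg W\cdot\binom{\gamma/2+w}{w}\leq H_W(\gamma)=H_Z(\gamma)\leq e\binom{\gamma+m}{m}.
$$
Since $\gamma=\Theta(d/\log d)$, this gives
\begin{equation}\label{eq-degW}
\deg W\leq O\left(D_j\,\sigma_{j+1}\,\log d\cdot\Big(\frac{\log d}{d}\Big)^{w-m-1}\right).
\end{equation}
In particular $\deg W\leq D_j\sigma_j$. By the inductive hypothesis, $W=Y\cap X_j$ with $Y$ irreducible, $\dim Y=w+j$ and $\deg W=D_j\deg Y$. If $w\geq m+2$, then \eqref{eq-degW} would give $\deg W=O(D_j/\lambda^2)<D_j$, which is impossible. So $w=m+1$.

We have $\deg Y\leq\sigma_0\leq d/\log^2d$, and the degrees of $f_1,\ldots,f_j$ satisfy the same final bound. Hence $W$ is cut out in degree $d/\log^2d$. By part (2) of Theorem~\ref{thm-bertini}, the variety $W\cap\V(f_{j+1})=Y\cap X_{j+1}$ is irreducible of dimension $m$ and degree $D_{j+1}\deg Y$. It contains $Z$, so it equals $Z$. This completes the induction, and the case $j=k$ is Theorem~\ref{thm-main}.

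\section{Consequences for Variety Evasion}\label{sec-evasive}

We can now obtain the optimal threshold discussed in the introduction.

\begin{cor}\label{cor-evasive}
In the setting of Theorem~\ref{thm-main}, assume also that $d_1\geq(\log d_k)^{2k+2}$. With probability $1-O(2^{-d_1/4})$:
\begin{enumerate}
\item Every irreducible subvariety of $X$ of positive dimension has degree at least $d_1\cdots d_k$, with equality only for linear sections of $X$.
\item For every variety $V\subset\P^n$ of dimension $k$ and degree less than $d_1$, the set $V\cap X$ is finite, and $|V\cap X|\leq\deg V\cdot d_1\cdots d_k$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) is contained in Theorem~\ref{thm-main}. For (2), suppose that $V\cap X$ contains an irreducible curve $C$. Let $V_0$ be a component of $V$ containing $C$, and let $V_j$ be a component of $V_{j-1}\cap\V(f_j)$ containing $C$. The dimension drops at most $k-1$ times, and $V_j=V_{j-1}$ whenever it does not drop. So $V_k\subset X$ has positive dimension and degree at most $\deg V\cdot d_2\cdots d_k<d_1\cdots d_k$, contradicting (1). The bound on $|V\cap X|$ is B\'ezout's inequality.
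\end{proof}

As observed in \cite{DKL}, part (2) always fails in degree $d_1$: take for $V$ a section of $\V(f_1)$ by a $(k+1)$-dimensional linear space.

The points of $\P^n(\F)$ lie on $X$ pairwise independently, each with probability $q^{-k}$. By the Paley--Zygmund inequality, $X$ has at least $q^{n-k}/2$ points over $\F$ with probability at least $1/6$. So for large $d_1$, Corollary~\ref{cor-evasive} yields variety evasive sets of the largest possible order over every finite field. The gain lies in the threshold $d_1$ and in the absence of any condition on $q$. We do not improve the intersection bounds of \cite{DKL,LNZ}.

\section{Comparison With Very General Varieties}\label{sec-compare}

Over the complex numbers, the case $n=3$ of the conjecture follows from the Noether--Lefschetz theorem. For threefolds in $\P^4$, Wu \cite{Wu} verified it for curves of degree at most $2d-2$. Koll\'ar's degeneration method \cite{Kollar} gives divisibility statements for curves of all degrees when $d$ is suitably composite, and Paulsen \cite{Paulsen} used it to prove the conjecture for a set of degrees $d$ of positive density. Chen, Church and Zhao \cite{CCZ} proved that curves on a general complex complete intersection of large degrees have degree at least $d_1\cdots d_k$. Part (1) of Corollary~\ref{cor-evasive} is a counterpart of their theorem over a fixed finite field. These arguments rely on deforming or degenerating the variety. Reduction modulo a prime can replace degeneration over a number field \cite{Totaro}, but a variety over $\F_2$ admits neither.

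A bound on $\deg Z$ in Theorem~\ref{thm-main} appears to be unavoidable. Schoen \cite{Schoen} showed that the Tate conjecture for divisors on surfaces over finite fields implies an integral $\ell$-adic Tate conjecture for one-cycles on smooth projective varieties over $\bF$, for every prime $\ell\neq p$. If so, every smooth hypersurface over $\bF$ of dimension at least three contains a curve of degree prime to $\ell$. Divisibility by $d$ then fails for some curve, unless $d$ is a power of $p$. Smooth hypersurfaces have positive density \cite{Poonen}, and Theorem~\ref{thm-main} says that on almost all of them such a curve has degree greater than $d^2/\log^4d$. The stronger conclusion $Z=Y\cap X$ cannot hold for all curves even over the complex numbers, by examples of Voisin \cite{Voisin}.

We do not know whether divisibility persists over a finite field beyond degree $d^2$, or whether the separation of the degrees in Theorem~\ref{thm-main} can be removed. It would also be interesting to construct explicitly a hypersurface that satisfies the conclusions of Theorem~\ref{thm-bertini}. Since Section~\ref{sec-proofmain} uses nothing else, this would make Theorem~\ref{thm-main} and Corollary~\ref{cor-evasive} explicit as well.

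\end{document}
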